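# Hereditary categories are locally quivers or curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finitely generated Ext-finite hereditary abelian categories over an algebraically closed field. A connected one is the category of nilpotent representations of a finite quiver, or is derived equivalent to the representations of an acyclic quiver or to the coherent sheaves on a weighted projective curve. We assume no Serre duality, tilting object, chain condition, or finiteness of the Grothendieck group. Every Ext-finite hereditary category is a directed union of finitely generated ones, so this determines the local structure of all of them. As applications we remove Serre duality from van Roosmalen's classification of numerically finite hereditary categories, and we prove a Gabriel theorem for continuous quivers.

## 1. Introduction

Let $k$ be an algebraically closed field. A *hereditary category* is an essentially small $k$-linear abelian category with finite-dimensional Hom and $\operatorname{Ext}^1$ spaces and with $\operatorname{Ext}^2=0$. A full subcategory is *wide* if it is closed under kernels, cokernels and extensions. We call $\mathcal A$ *finitely generated* if $\mathcal A=\operatorname{wide}(G)$ for some object $G$, or equivalently if $D^b(\mathcal A)$ has a classical generator. We call it *numerically finite* if its Euler form has finite rank.

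Write $\operatorname{nil}Q$ for the finite-dimensional nilpotent representations of a quiver $Q$; loops and oriented cycles are allowed. Write $\operatorname{coh}\mathbb X$ for the coherent sheaves on a weighted projective curve, that is, the coherent modules over a hereditary order on a smooth connected projective curve.

The continuous quivers of Igusa, Rock and Todorov [IRT] give hereditary categories with objects of infinite length. Rock [Ro] showed that they have no Auslander–Reiten translation. He also showed that their extensions are nevertheless governed by an "Auslander–Reiten space" resembling the Auslander–Reiten quiver of $A_n$. This raises a general question: which hereditary categories exist once the Auslander–Reiten translation, and with it Serre duality, is given up?

### Previous results

- Happel [H] proved that a connected hereditary category with a tilting object is derived equivalent to $\operatorname{mod}kQ$, with $Q$ finite acyclic, or to the sheaves on a weighted projective line.
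- Reiten and Van den Bergh [RV] classified the noetherian hereditary categories with Serre duality.
- Van Roosmalen classified the hereditary categories with Serre duality that are numerically finite [vR2] or directed [vR1].
- Elagin and Lunts [EL] and Elagin [E] described the wide subcategories of $\operatorname{coh}\mathbb X$. The categories $\operatorname{nil}Q$ appear there.

Each of these results assumes Serre duality, a hypothesis that implies it, or a given embedding in a curve.

### New results

**Theorem A.** *A connected finitely generated hereditary category is*

1. *equivalent to $\operatorname{nil}Q$ for a finite quiver $Q$, or*
2. *derived equivalent to $\operatorname{mod}kQ$ for a finite acyclic quiver $Q$, or*
3. *derived equivalent to $\operatorname{coh}\mathbb X$ for a weighted projective curve $\mathbb X$.*

Conversely, all these categories are finitely generated. Call a hereditary category **classical** if it is a finite product of categories of types 2 and 3. Classical categories have Serre duality. So in a connected finitely generated hereditary category, a single object of infinite length forces Serre duality.

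**Corollary B.**

(a) *Every connected hereditary category is a directed union of wide subcategories $\operatorname{nil}Q$ with $Q$ finite, or a directed union of connected classical wide subcategories.*

(b) *A hereditary category whose bounded derived category has a strong generator is classical. In particular this holds if the derived category is smooth and proper.*

**Theorem C.** *A connected numerically finite hereditary category is classical, or is equivalent to $\operatorname{nil}Q$ for a possibly infinite quiver $Q$.*

For a nonempty totally ordered set $L$, let $A_L$ be the poset $L$. Let $D_L$ be $L$ with two incomparable elements placed above it. For such a poset $\Delta$, let $\operatorname{mod}k\Delta$ denote the finitely presented contravariant representations. A *brick* is an object with endomorphism ring $k$.

**Theorem D (continuous Gabriel theorem).** *All indecomposables of a connected hereditary category are bricks if and only if it is derived equivalent to $\operatorname{mod}k\Delta$, where $\Delta$ is $A_L$, $D_L$, $E_6$, $E_7$ or $E_8$.*

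Theorem D extends the classification in [vR1] to categories without Serre duality. These include Rock's categories.

### Method

We choose an object $Y$ that generates the category as a *Serre* subcategory, and we minimize $\dim\operatorname{Ext}^1(Y,Y)$. In a minimal counterexample, perpendicular calculus lets us arrange that there are no maps between $Y$ and exceptional objects. An inequality for the Euler form then produces a spherical object, and from that object we recover a curve.

Perpendicular calculus goes back to Geigle and Lenzing [GL]. Minimizing self-extensions to find spherical objects is an idea of [vR2], where it is used together with Serre duality. We use the theorems of [H] and [vR2] and do not reprove them.

## 2. Conventions and quoted results

We write $\operatorname{Ext}=\operatorname{Ext}^1$, and $\hom$, $\operatorname{ext}$ for dimensions. Put
$$\chi(X,Y)=\hom(X,Y)-\operatorname{ext}(X,Y),\qquad (X,Y)=\chi(X,Y)+\chi(Y,X).$$
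An object is *rigid* if it has no self-extensions. It is *exceptional* if it is a rigid brick. The wide subcategory $\mathcal B^\perp$ consists of the objects $X$ with $\operatorname{RHom}(\mathcal B,X)=0$, and ${}^\perp\mathcal B$ is defined dually. A classical subcategory is always understood to be wide. A *length category* is one in which all objects have finite length.

**(F1)** In a hereditary category, Ext is right exact in each variable, and every bounded complex is the sum of its shifted cohomology objects. Wide subcategories $\mathcal W$ are hereditary. They correspond to the thick subcategories $D^b(\mathcal W)\subset D^b(\mathcal A)$. See [E, §3].

**(F2)** If $X,Y$ are indecomposable and $\operatorname{Ext}(Y,X)=0$, then every nonzero map $X\to Y$ is mono or epi [HR, Lemma 4.1]. Hence indecomposable rigid objects are exceptional.

**(F3)** A hereditary length category is equivalent to $\operatorname{nil}Q$, where the vertices of $Q$ are its simple objects (Gabriel; see [E, Theorem C]).

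**(F4)** An object *strongly generates* $D^b(\mathcal A)$ if every object is obtained from it by sums, shifts, summands and a uniformly bounded number of cones. In that case $D^b(\mathcal A)$ is saturated [BV, Theorem 1.3]. It then has a Serre functor, and every exact functor from it to an Ext-finite triangulated category has both adjoints [BK]. If moreover $\mathcal A$ is a length category, then $\mathcal A\simeq\operatorname{mod}kQ$ with $Q$ finite acyclic [BV, §2.5].

**(F5)** Let $\mathcal A$ be connected and hereditary with Serre duality. If it is numerically finite, it is classical or derived equivalent to a tube, meaning $\operatorname{nil}Q$ for an oriented cycle $Q$. If it has no exceptional objects, it is derived equivalent to a homogeneous tube or to the sheaves on a smooth projective curve. In particular it is then numerically finite. See [vR2, Theorems 1 and 3].

**(F6)** Suppose $\operatorname{End}C=k=\operatorname{Ext}(C,C)$, and that composition
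$$\operatorname{Hom}(M,C)\times\operatorname{Hom}(C,M[1])\to\operatorname{Ext}(C,C)$$
is a perfect pairing for all $M\in D^b(\mathcal A)$. We then call $C$ *spherical*. The twist $M\mapsto\operatorname{Cone}(\operatorname{RHom}(C,M)\otimes C\to M)$ is an autoequivalence [ST], [HKP, Lemma 3.1].

Call a hereditary category **good** if it is the product of a classical category and a length category with finitely many simples. By (F3), Theorem A says that finitely generated hereditary categories are good. Note that a finitely generated length category has finitely many simples.

## 3. Classical subcategories

**Lemma 3.1.**

(a) *A hereditary category is classical if and only if it is numerically finite and its derived category has a strong generator. In particular, being classical and being good are self-dual properties.*

(b) *If $\mathcal B\subset\mathcal A$ and $\mathcal B'\subset\mathcal B^\perp$ are classical, so is $\operatorname{wide}(\mathcal B,\mathcal B')$. The rank of its Euler form is at least the sum of the two ranks.*

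(c) *If $I$ is rigid, then $\operatorname{wide}(I)$ is classical.*

*Proof.* The two properties in (a) pass from the components of a semiorthogonal decomposition to the whole category. For strong generation this is immediate. The Euler form is block triangular, and its off-diagonal block has finite rank because of the adjoints in (F4).

A smooth projective curve has both properties [BV]. The derived categories of acyclic quivers and weighted curves have semiorthogonal decompositions into exceptional objects and at most one curve. So classical categories have both properties. The converse follows from (F4) and (F5), since tubes are excluded by (F4). This proves (a) and (b).

Part (c) is Happel's theorem, because $I$ is a tilting object of $\operatorname{wide}(I)$. ∎

**Lemma 3.2.** *A connected classical category $\mathcal B$ with a nonzero projective or injective object is a length category.*

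*Proof.* By duality, assume there is a nonzero projective. Nonzero maps between indecomposable projectives are mono, so their Euler matrix is unitriangular. Hence there are finitely many of them. Let $P$ be their sum.

Subobjects of projectives are projective. So the quotients of the objects $P^r$ form a length category $\mathcal B_0=\operatorname{wide}(P)\simeq\operatorname{mod}\operatorname{End}P$.

The Serre functor $\nu$ identifies projectives with injectives. Thus every nonzero injective receives a nonzero map from $P$. The quotient of $\nu P$ by the trace of $P$ is injective and receives no such map, so it is zero. Therefore $\nu P$ lies in $\mathcal B_0$ and is an injective cogenerator there. It follows that
$$\mathcal B_0^\perp=P^\perp={}^\perp(\nu P)={}^\perp\mathcal B_0.$$
So $\mathcal B_0$ is a direct factor, and $\mathcal B=\mathcal B_0$. ∎

Let $\mathcal B\subset\mathcal A$ be classical. By (F4), each $X\in\mathcal A$ lies in a triangle $RX\to X\to LX$ with $RX\in D^b(\mathcal B)$ and $LX\in D^b(\mathcal B^\perp)$. By adjunction and the vanishing of $\operatorname{Ext}^i$ for $i\ne0,1$,
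$$RX=R^0X\oplus R^1X[-1],\qquad LX=FX\oplus NX[1].$$
Here $R^1X$ is injective in $\mathcal B$, because $\operatorname{Ext}(Z,R^1X)$ is a summand of $\operatorname{Ext}^2(Z,X)$ for $Z\in\mathcal B$. Likewise $NX$ is projective in $\mathcal B^\perp$. We have an exact sequence
$$0\to NX\to R^0X\to X\to FX\to R^1X\to0. \tag{1}$$
The functor $F$ is left adjoint to the inclusion of $\mathcal B^\perp$, and
$$\operatorname{Ext}(X,Z)=\operatorname{Ext}(FX,Z)\oplus\operatorname{Hom}(NX,Z)\qquad(Z\in\mathcal B^\perp). \tag{2}$$

**Lemma 3.3.**

(a) *A connected classical Serre subcategory $\mathcal B\subset\mathcal A$ that is not a length category is a direct factor of $\mathcal A$.*

(b) *Suppose $\ell:\mathcal A\to\mathbb Z_{\ge0}$ is additive on exact sequences and its kernel is classical. Then $\mathcal A$ is the product of a classical category and a length category.*

(c) *If $\mathcal B\subset\mathcal A$ is classical and $\mathcal B^\perp$ is good, then $\mathcal A$ is good.*

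*Proof.* (a) By Lemma 3.2 we have $R^1=0$. So $R^0$ is exact, and $\mathcal B^\perp=\ker R^0$ is a Serre subcategory. Dually, the left adjoint to $D^b(\mathcal B)\to D^b(\mathcal A)$ sends each $Z\in\mathcal A$ to an object $Z'\in\mathcal B$. For $Z\in\mathcal B^\perp$, the image of the unit $Z\to Z'$ lies in $\mathcal B\cap\mathcal B^\perp=0$. Hence $Z'=0$, that is, $Z\in{}^\perp\mathcal B$.

(b) The kernel of $\ell$ is a Serre subcategory. By (a) we may split off those of its components that are not length categories, and so assume that it is a length category. The adjoints show that every object has a largest subobject and a largest quotient in $\ker\ell$. Along a monotone chain of subobjects, $\ell$ is eventually constant. So every such chain stabilizes.

(c) Write $\mathcal B^\perp=\mathcal M\times\mathcal N$, with $\mathcal M$ classical and $\mathcal N$ a length category with finitely many simples. Let $P$ be the sum of the indecomposable projectives of $\mathcal N$. Then $\mathcal M'=\mathcal M\times\operatorname{wide}(P)$ is a classical Serre subcategory of $\mathcal B^\perp$ containing all its projectives.

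Let $\ell(X)$ be the length of $FX$ in $\mathcal B^\perp/\mathcal M'$. Every $NX$ lies in $\mathcal M'$, so the long exact sequence for $L$ shows that $\ell$ is additive. Its kernel is the classical category $\operatorname{wide}(\mathcal B,\mathcal M')$. Apply (b), and note that $\mathcal A$ is finitely generated. ∎

## 4. Serre generators

An object $Y$ is a *Serre generator* of $\mathcal A$ if no proper Serre subcategory contains it. Equivalently, every object has a finite filtration by subquotients of $Y$. If $\mathcal A$ is also finitely generated, it follows that
$$\mathcal A=\operatorname{wide}(Y\oplus U)=\operatorname{wide}(Y\oplus Y^n/U)\quad\text{for some }U\subset Y^n. \tag{3}$$

**Lemma 4.1.** *Let $Z$ be a quotient of an object $Y$, and let $U$ be the intersection of the kernels of all maps $Y\to Z$. Then*
$$\operatorname{ext}(U,U)\le\operatorname{ext}(Y,Y)-\operatorname{ext}(Y,Z).$$
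*Dually, let $Z\subset Y$, and let $U$ be the sum of the images of all maps $Z\to Y$. Then*
$$\operatorname{ext}(Y/U,Y/U)\le\operatorname{ext}(Y,Y)-\operatorname{ext}(Z,Y).$$

*Proof.* Consider the exact sequence
$$\operatorname{Hom}(Y,Y/U)\xrightarrow{\partial}\operatorname{Ext}(Y,U)\to\operatorname{Ext}(Y,Y)\to\operatorname{Ext}(Y,Y/U)\to0.$$
Since $Y/U$ embeds in a power of $Z$, every map $Y\to Y/U$ vanishes on $U$. So the surjection $\operatorname{Ext}(Y,U)\to\operatorname{Ext}(U,U)$ kills the image of $\partial$. Finally, $Z$ is a quotient of $Y/U$, so $\operatorname{ext}(Y,Y/U)\ge\operatorname{ext}(Y,Z)$. ∎

In the next two lemmas, $\mathcal A$ is finitely generated and $Y$ is a Serre generator.

**Lemma 4.2.** *Let $(U_j)$ be a monotone chain of subobjects of $Y$ whose inclusions induce isomorphisms on $\operatorname{Ext}(Y,-)$. Then the chain stabilizes.*

*Proof.* By (3), choose a generator $G\subset Y^r$. The functor $\operatorname{Ext}(G,-)$ is a quotient of $\operatorname{Ext}(Y,-)^r$. So the inclusions induce surjections between the spaces $\operatorname{Ext}(G,U_j)$, and these spaces have bounded dimension. The spaces $\operatorname{Hom}(G,U_j)$ form a chain in $\operatorname{Hom}(G,Y)$. Both systems stabilize. The factors of the chain therefore eventually lie in $G^\perp=0$. ∎

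Call a classical subcategory $\mathcal B$ **adapted** to $Y$ if $R^1Y=0$, or equivalently if $Y\to FY$ is onto. Since $R^1Y$ is injective in $\mathcal B$, there are two basic examples:

- $\mathcal B=\operatorname{wide}(I)$, where $I$ is rigid and $\operatorname{Ext}(I,Y)=0$;
- $\mathcal B$ is connected and not a length category (Lemma 3.2).

**Lemma 4.3.** *If $\mathcal B$ is adapted, there are a classical subcategory $\mathcal B'\supset\mathcal B$ and an exact sequence*
$$0\to T\to Y\to Y'\to0,\qquad T\in\mathcal B',\quad Y'\in\mathcal B'^\perp,$$
*such that $\mathcal B'^\perp$ is finitely generated with Serre generator $Y'$. Every map from an object of $\mathcal B$ to $Y$ lands in $T$, and $\operatorname{ext}(Y',Y')\le\operatorname{ext}(Y,Y)$.*

*Proof.* By (3), choose a generator $G$ that is a quotient of some $Y^r$. Enlarge $\mathcal B$, among adapted classical subcategories, so that $\operatorname{ext}(G,FG)$ is minimal. Put $P=NG$ and $\mathcal B'=\operatorname{wide}(\mathcal B,P)$. This is classical by Lemma 3.1. Mark its associated functors with primes.

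Since $P$ is projective in $\mathcal B^\perp$, the object $F'X$ is the quotient of $FX$ by the trace of $P$. So $\mathcal B'$ is adapted. By (2),
$$\operatorname{ext}(G,F'G)=\operatorname{ext}(FG,F'G)\le\operatorname{ext}(FG,FG)=\operatorname{ext}(G,FG)-\hom(P,FG).$$
Minimality gives $\operatorname{Hom}(P,FG)=0$. Hence $L'G=L'(FG\oplus P[1])=FG$.

Thus $N'G=0$, and $F'G$ generates $\mathcal B'^\perp$. It is a quotient of $(F'Y)^r$, so $Y'=F'Y$ is a Serre generator. The generator in (3) has $Y$ as a summand, so $N'Y=0$ and (1) gives the required sequence. Finally, $\operatorname{ext}(Y',Y')=\operatorname{ext}(Y,Y')\le\operatorname{ext}(Y,Y)$. ∎

**Corollary 4.4.** *In any hereditary category, finitely many subquotients of a rigid object $E$ lie in a common classical subcategory.*

*Proof.* They lie in a wide subcategory $\mathcal A$ generated by $E$ and finitely many quotients of $E$. Apply Lemma 4.3 with $Y=E$ and $\mathcal B=\operatorname{wide}(E)$. Then $Y'=0$, so $\mathcal A=\mathcal B'$. ∎

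## 5. An inequality for the Euler form

**Lemma 5.1.** *Suppose $\operatorname{Hom}(X,Z)\ne0$. If all nonzero maps $X\to Z$ are epi and $Z$ is not rigid, then*
$$\operatorname{ext}(Z,X)\ge\hom(X,Z)+\operatorname{ext}(Z,Z)-1.$$
*If they are all mono and $X$ is not rigid, the same holds with $\operatorname{ext}(X,X)$ in place of $\operatorname{ext}(Z,Z)$.*

*Proof.* In the first case, each nonzero map induces a surjection $\operatorname{Ext}(Z,X)\to\operatorname{Ext}(Z,Z)$. So the kernel of
$$\operatorname{Hom}(X,Z)\otimes\operatorname{Ext}(Z,Z)^*\to\operatorname{Ext}(Z,X)^*$$
contains no nonzero pure tensor. Its projectivization misses the Segre variety, and the inequality follows. (This is Hopf's lemma.) The second case is dual. ∎

**Lemma 5.2.** *Suppose there are a monomorphism $X\to Z$ with cokernel $D$ and an epimorphism $X\to Z$. Then $\chi(T,D)\ge0$ for every object $T$, and $\chi(D,D)=0$.*

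*Proof.* We have $\hom(T,X)\le\hom(T,Z)$ and $\operatorname{ext}(T,X)\ge\operatorname{ext}(T,Z)$. This gives the first claim. If $K$ is the kernel of the epimorphism, then $[D]=-[K]$ in the Grothendieck group. So $0\le\chi(D,D)=-\chi(K,D)\le0$. ∎

**Proposition 5.3.** *Let $Y$ be a brick with no nonzero rigid subobject or quotient. Then $(X,Y)\le0$ for every object $X$.*

*Proof.* First suppose $\operatorname{Hom}(Y,X)=0$, and induct on $\operatorname{ext}(Y,X)$. We may assume that $X$ is indecomposable and $\operatorname{Hom}(X,Y)\ne0$.

Suppose some nonzero map $X\to Y$ is neither mono nor epi. Let $K$ be its kernel and $I$ its image. Then $\operatorname{Hom}(Y,K)=0=\operatorname{Hom}(Y,I)$, so
$$\operatorname{ext}(Y,X)=\operatorname{ext}(Y,K)+\operatorname{ext}(Y,I).$$
The two terms are at least $\operatorname{ext}(I,K)>0$ and $\operatorname{ext}(I,I)>0$ respectively. Induction applies to $K$ and $I$.

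So assume every nonzero map $X\to Y$ is mono or epi. If all are mono, or all are epi, Lemma 5.1 gives $\hom(X,Y)\le\operatorname{ext}(Y,X)$, which suffices. Otherwise there are both a mono $f$ and an epi. Then $X$ is a brick, since $ft$ would be neither mono nor epi for a nonzero nilpotent $t\in\operatorname{End}X$. Neither $X$ nor $Y$ is rigid, so Lemma 5.2 gives $(X,Y)=\chi(X,X)+\chi(Y,Y)\le0$.

The case $\operatorname{Hom}(X,Y)=0$ is dual.

For general $X$, induct on $\operatorname{ext}(Y,X)+\operatorname{ext}(X,Y)$. Suppose a nonzero map $X\to Y$ has kernel $K$ and image $I\ne Y$. Then $\operatorname{Hom}(Y,I)=0$, so $(I,Y)\le0$. Moreover
$$\operatorname{ext}(Y,K)=\operatorname{ext}(Y,X)-\operatorname{ext}(Y,I)<\operatorname{ext}(Y,X),\qquad\operatorname{ext}(K,Y)\le\operatorname{ext}(X,Y).$$
So induction applies to $K$. A nonzero map $Y\to X$ that is not mono is treated dually. In the remaining case, Lemma 5.1 gives both $\hom(X,Y)\le\operatorname{ext}(Y,X)$ and $\hom(Y,X)\le\operatorname{ext}(X,Y)$. ∎

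## 6. A minimal counterexample

Assume Theorem A is false. Consider all pairs $(\mathcal A,Y)$ in which $\mathcal A$ is finitely generated but not good, and $Y$ is a Serre generator. Let $d$ be the least value of $\operatorname{ext}(Y,Y)$, and call a pair attaining it *minimal*. Thus:

**(M)** A finitely generated hereditary category with a Serre generator $Z$ such that $\operatorname{ext}(Z,Z)<d$ is good.

**Lemma 6.1.** *Let $(\mathcal A,Y)$ be minimal. Write $Y=\bigoplus Y_i$ with each $Y_i$ indecomposable, and let $m\le d$ be the number of nonrigid summands. Let $\mathfrak n\subset\operatorname{End}Y$ be the annihilator of $\operatorname{Ext}(Y,Y)$ under postcomposition.*

(a) *The ideal $\mathfrak n$ has codimension $m$.*

(b) *The subobject $\mathfrak nY$ is a quotient of a rigid object $I$ with $\operatorname{Ext}(I,Y)=0$.*

(c) *We have $\hom(Y,Y/\mathfrak nY)=m$ and $\operatorname{ext}(Y,Y/\mathfrak nY)=d$.*

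(d) *If $\mathfrak n=0$, the $Y_i$ are nonrigid bricks and $\operatorname{RHom}(Y_i,Y_j)=0$ for $i\ne j$.*

*Proof.* First, $\operatorname{Ext}(Y_i,Y_j)=0$ for $i\ne j$. Otherwise, replacing $Y_i\oplus Y_j$ by a nonsplit extension gives a Serre generator $Z$ with $\operatorname{ext}(Z,Z)\le\operatorname{ext}(Y,Z)<d$.

Consider the following endomorphisms of $Y$:

- maps $Y_i\to Y_j$ with $i\ne j$;
- identities of rigid summands;
- nilpotent endomorphisms of a summand.

We claim that the image $Z$ of any of them satisfies $\operatorname{Ext}(Y,Z)=0=\operatorname{Ext}(Z,Y)$.

In the first case, $\operatorname{Ext}(Z,Z)$ is a quotient of $\operatorname{Ext}(Y_j,Y_i)=0$. By (F2), $Z$ is zero or isomorphic to a rigid summand. This settles the first two cases.

In the third case, $Z$ is a proper subobject of some $Y_i$. So every composite $Y\to Z\subset Y$ lies in the radical $J$ of $\operatorname{End}Y$. The common kernel $U$ of the maps $Y\to Z$ therefore contains $Y^J=\bigcap_{f\in J}\ker f$. The subobjects killed by the powers of $J$ form a finite filtration of $Y$ whose factors embed in powers of $Y^J$. Hence $U$ is a Serre generator. Lemma 4.1 and (M) give $\operatorname{Ext}(Y,Z)=0$. The other vanishing is dual, and the claim is proved.

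It follows that all the listed endomorphisms lie in $\mathfrak n$. The identities of the nonrigid summands span a complement to their span, and act linearly independently on $\operatorname{Ext}(Y,Y)$. So the listed endomorphisms span $\mathfrak n$. This proves (a) and (d).

Choose a basis of $\mathfrak n$ among them, and let $I$ be the direct sum of the images. Then $\operatorname{Ext}(Y,I)=0=\operatorname{Ext}(I,Y)$. Since $I$ embeds in a power of $Y$, it is rigid. This proves (b). Also $\operatorname{Ext}(Y,\mathfrak nY)=0$, so $\operatorname{Hom}(Y,\mathfrak nY)=\mathfrak n$. This gives (c). ∎

Call a minimal pair *right reduced* if $\operatorname{Hom}(\mathcal B,Y)=0$ for every adapted classical subcategory $\mathcal B$. Define *left reduced* dually.

**Proposition 6.2.** *There is a minimal pair that is both right and left reduced.*

*Proof.* Suppose a minimal pair $(\mathcal A,Y)$ is not right reduced. Apply Lemma 4.3 to an adapted $\mathcal B$ with $\operatorname{Hom}(\mathcal B,Y)\ne0$. When $\mathfrak n\ne0$, choose $\mathcal B=\operatorname{wide}(I)$ with $I$ as in Lemma 6.1. By Lemma 3.3(c), the new pair $(\mathcal B'^\perp,Y')$ is minimal. The kernel of $Y\to Y'$ is nonzero and contains $\mathfrak nY$.

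We show that this process terminates. Otherwise it yields minimal pairs $(\mathcal A^{(j)},Y^{(j)})$ for $j\ge0$, with invariants $\mathfrak n_j$ and $m_j\le d$. Discard an initial segment so that $m_0\ge m_j$ for all $j$, and put $Y=Y^{(0)}$. Define $U_j\subset Y$ by
$$Y/U_j=Y^{(j)}/\mathfrak n_jY^{(j)}.$$
This ascending chain does not stabilize, because it interlaces the strictly increasing kernels of the maps $Y\to Y^{(j)}$.

The kernel of $Y\to Y^{(j)}$ lies in ${}^\perp\mathcal A^{(j)}$. So Lemma 6.1(c) gives $\hom(Y,Y/U_j)=m_j$ and $\operatorname{ext}(Y,Y/U_j)=d$. Consider the exact sequence
$$\operatorname{End}Y\xrightarrow{\alpha}\operatorname{Hom}(Y,Y/U_j)\to\operatorname{Ext}(Y,U_j)\xrightarrow{\beta}\operatorname{Ext}(Y,Y)\to\operatorname{Ext}(Y,Y/U_j)\to0.$$
Comparing dimensions gives $\beta=0$. Endomorphisms in $\ker\alpha$ factor through $U_j$, so they lie in $\mathfrak n_0$. Thus $\alpha$ has rank at least $m_0\ge m_j$, and is onto. Hence $\operatorname{Ext}(Y,U_j)=0$ for all $j$. This contradicts Lemma 4.2.

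So we reach a right reduced pair. Now run the dual process, which also terminates. Each step replaces $(\mathcal A,Y)$ by a pair $(\mathcal A',Y')$ with $Y'\subset Y$ and $\operatorname{RHom}(\mathcal A',Y/Y')=0$. For every classical $\mathcal B\subset\mathcal A'$ we then have $RY'=RY$. So the pair stays right reduced. ∎

## 7. Proof of Theorem A

Fix a pair $(\mathcal A,Y)$ as in Proposition 6.2. By Lemma 6.1 and the two examples of adapted subcategories, it has the following properties and their duals.

- **(R0)** $Y=\bigoplus Y_i$, where the $Y_i$ are nonrigid bricks and $\operatorname{RHom}(Y_i,Y_j)=0$ for $i\ne j$.
- **(R1)** If $E$ is exceptional and $\operatorname{Hom}(Y,E)\ne0$, then $\operatorname{Ext}(Y,E)\ne0$.
- **(R2)** A connected good wide subcategory $\mathcal B$ with $\operatorname{Hom}(Y,\mathcal B)\ne0$ is a length category.

We derive a contradiction in five steps.

### Step 1. There is no simple quotient $S$ of $Y$ with $\operatorname{Ext}(Y,S)\ne0$.

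Suppose there is one. Let $K$ be the common kernel of the maps $Y\to S$, so that $Y/K$ is a power of $S$. By Lemma 4.1, $\operatorname{ext}(K,K)<d$. Let $\mathcal A'$ be the Serre subcategory generated by $K$. By (M), $\mathcal A'\ne\mathcal A$, so $S\notin\mathcal A'$.

We show that $\mathcal A'$ is finitely generated. A generator of $\mathcal A$ has a finite filtration whose factors are $S$ or lie in $\mathcal A'$. Let $\mathcal W_1\subset\mathcal A'$ be the wide subcategory generated by $K$ and the factors in $\mathcal A'$. Put $\mathcal W_2=\operatorname{wide}(S)$. There are no nonzero maps between $\mathcal W_1$ and $\mathcal W_2$ in either direction.

The extension closure $\mathcal F$ of $\mathcal W_1\cup\mathcal W_2$ is wide, by a form of Ringel's simplification argument [Ri]. Write $*$ for the associative extension product in $D^b(\mathcal A)$. Taking kernels and cokernels gives $\mathcal W_i*\mathcal W_j[1]\subset\mathcal W_j[1]*\mathcal W_i$ for all $i,j$. Hence $\mathcal F*\mathcal F[1]\subset\mathcal F[1]*\mathcal F$. So the kernel and cokernel of any map in $\mathcal F$ lie in $\mathcal F$.

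Thus $\mathcal F=\mathcal A$, and therefore $\mathcal A'=\mathcal W_1$. By (M), $\mathcal A'$ is good. Those of its components that are not length categories are direct factors of $\mathcal A$, by Lemma 3.3(a). In the remaining factor of $\mathcal A$, every object is filtered by $S$ and objects of finite length. So $\mathcal A$ is good, a contradiction.

In particular, no $Y_i$ is simple.

### Step 2. Every exceptional object $E$ satisfies $\operatorname{Hom}(Y,E)=0=\operatorname{Hom}(E,Y)$.

By duality it suffices to rule out a nonzero map $Y_i\to E$. Let $C$ be the image of such a map.

*Every nonzero quotient $C'$ of $C$ has $\operatorname{Ext}(Y,C')\ne0$.* By Corollary 4.4, an indecomposable summand of $C'$ lies in a connected classical subcategory. By (R2) and (F4), this subcategory is $\operatorname{mod}kQ$ with $Q$ acyclic. So $C'$ has an exceptional quotient, and (R1) applies to that quotient.

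Call a nonzero quotient $C'$ of $C$ *closed* if every nonzero map $Y\to C'$ is onto.

*Every nonzero quotient $C_0$ of $C$ has a closed quotient.* Otherwise there is an infinite sequence $C_{j+1}=C_j/I_j$, where $I_j$ is the image of a nonzero, nonsurjective map from some $Y_l$ to $C_j$.

This map is not mono. For $l\ne i$, a monomorphism would make $Y_l$ a subquotient of $Y_i$, and deleting $Y_l$ from $Y$ would contradict (M). For $l=i$, it would make $Y_i$ a proper subobject of its own quotient $C_j$. By Corollary 4.4, these two objects would lie in a connected classical subcategory, which is a length category by (R2). That is impossible.

So $I_j$ is a proper quotient of $Y_l$, and $\operatorname{Hom}(I_j,Y)=0$ by (R0). Therefore
$$\chi(C_{j+1},Y)=\chi(C_j,Y)+\operatorname{ext}(I_j,Y).$$
These numbers are at most $\hom(Y,Y)$. So there is $j_0$ such that $\operatorname{Ext}(I_j,Y)=0$ for $j\ge j_0$. Then $\operatorname{Ext}(I_j,I_{j'})=0$ for $j,j'\ge j_0$. The kernel of $C_{j_0}\to C_{j_0+n}$ is thus a direct sum of $n$ nonzero quotients of $Y$. This gives $\hom(Y,C_{j_0})\ge n$ for all $n$, which is absurd.

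By Step 1, $C$ has no simple quotient. So there is an infinite sequence of proper epimorphisms $C_1\to C_2\to\cdots$ between closed quotients. Their kernels $T_j$ satisfy $\operatorname{Hom}(Y,T_j)=0$.

The numbers $\operatorname{ext}(Y,C_j)$ are nonincreasing and positive. The numbers $\hom(Y,C_j)$ are nondecreasing. They are at most $d^2$, because each nonzero map $Y\to C_j$ induces a nonzero map $\operatorname{Ext}(Y,Y)\to\operatorname{Ext}(Y,C_j)$. Both sequences stabilize, so eventually $T_j\in Y^\perp$. The kernels of the maps $Y\to C_j$ now contradict Lemma 4.2.

### Step 3. Finding a spherical object.

By Step 2 and (F2), no $Y_i$ has a nonzero rigid subobject or quotient. Proposition 5.3 shows that each function $-(Y_i,-)$ is nonnegative. Hence
$$\mathcal A^\circ=\{Z:(Y,Z)=0\}$$
is a Serre subcategory, and each $(Y_i,-)$ vanishes on it.

Suppose $\operatorname{Hom}(Y,Z)=0=\operatorname{Hom}(Z,Y)$ for all $Z\in\mathcal A^\circ$. The equation $(Y,Z)=0$ then gives $\mathcal A^\circ\subset Y^\perp$. In a monotone chain of subobjects of $Y$, all but finitely many factors lie in $\mathcal A^\circ$. By Lemma 4.2, $Y$ has finite length. So $\mathcal A$ is good, a contradiction.

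After dualizing if necessary, some $X=Y_i$ therefore has a nonzero quotient $C\in\mathcal A^\circ$. Since $X$ is not simple, we may take $C$ to be a proper quotient.

We may also assume that $X$ does not embed in $C$. Indeed, suppose it does, with cokernel $D$. Then $\hom(X,C)\ge2$ and $\operatorname{ext}(X,C)\le\operatorname{ext}(X,X)$, so $\chi(X,D)\ge1$. By Lemma 5.2, the additive function $\chi(-,D)$ is nonnegative and vanishes on $D$. So $D\ne0$ and $X$ does not embed in $D$. Replace $C$ by $D$.

Among the nonzero images of maps $X\to C$, choose one that minimizes $\hom(X,-)$, and rename it $C$. It is a proper quotient of $X$, it lies in $\mathcal A^\circ$, and every nonzero map $X\to C$ is onto. Consequently $C$ is a nonrigid brick and $\operatorname{Hom}(C,X)=0$.

Put $h=\hom(X,C)$. The equation $(X,C)=0$ and Lemma 5.1 give
$$h-\operatorname{ext}(X,C)=\operatorname{ext}(C,X)\ge h+\operatorname{ext}(C,C)-1.$$
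Hence
$$\operatorname{ext}(X,C)=0,\qquad\operatorname{ext}(C,C)=1,\qquad\operatorname{ext}(C,X)=h. \tag{4}$$

Every nonzero map $X\to C$ induces a surjection $\operatorname{Ext}(C,X)\to\operatorname{Ext}(C,C)$. So the pairing in (F6) is perfect for all shifts of $X$ and $C$. By the five lemma, $C$ is spherical in $D^b(\mathcal W)$, where
$$\mathcal W=\operatorname{wide}(X,C).$$

We need one more consequence of minimality:
$$Z\subset X\ \text{ and }\ \operatorname{Hom}(Z,C)=0\quad\Longrightarrow\quad\operatorname{Ext}(Z,X)=0. \tag{5}$$
Suppose this fails for some $Z$. Let $U$ be the trace of $Z$ in $X$, and put $\bar X=X/U$. Lemma 4.1 gives $\operatorname{ext}(\bar X,\bar X)<d$. Since $\operatorname{Hom}(U,C)=0$, the object $C$ is a quotient of $\bar X$ and $\operatorname{Ext}(\bar X,C)=0$.

By (M), $\operatorname{wide}(\bar X,C)$ is good. By (R2), its component containing $C$ is a length category. Let $S$ be a simple quotient of $C$ in that component. As a quotient of $X$, it is not rigid. So $\chi(S',S)\le0$ for every simple $S'$ of the component, and hence $\chi(\bar X,S)\le0$. But $\operatorname{Hom}(\bar X,S)\ne0$ and $\operatorname{Ext}(\bar X,S)=0$. This contradiction proves (5).

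### Step 4. The category $D^b(\mathcal W)$ has a strong generator.

We construct the analogue of a finite map to $\mathbb P^1$. Starting with $X_0=X$, form the universal extensions
$$0\to X_n\to X_{n+1}\to C^h\to0.$$
By induction, $\operatorname{Hom}(C,X_n)=0$ and $\operatorname{ext}(C,X_n)=h$. Since $C$ is spherical, $\operatorname{Ext}(X_n,C)=0$ and $\hom(X_n,C)=h$. In particular, every map $X_{n+1}\to C$ factors through $C^h$.

By (4), the maps $\operatorname{Ext}(X,X_n)\to\operatorname{Ext}(X,X_{n+1})$ are onto. Fix $n$ for which this map is bijective, and put $X'=X_{n+1}$. The map $X\to C^h$ given by a basis of $\operatorname{Hom}(X,C)$ then lifts to a map $x:X\to X'$. Let $s:X\to X'$ be the inclusion. Under $\operatorname{RHom}(-,C)$, the map $x$ becomes an isomorphism and $s$ becomes zero. Put
$$Z_t=\operatorname{Cone}(x-ts)\quad(t\in k),\qquad Z_\infty=X'/X\in\operatorname{wide}(C).$$
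Then $\operatorname{RHom}(Z_t,C)=0$ for $t\in k$. Since $C$ is spherical,
$$\operatorname{RHom}(Z_t,Z_\infty)=0=\operatorname{RHom}(Z_\infty,Z_t)\qquad(t\in k). \tag{6}$$
Moreover,
$$\operatorname{Hom}(Z_t,X[j])=0\qquad(t\in\mathbb P^1,\ j\ge2). \tag{7}$$
This is clear for $t=\infty$. For $t\in k$ we have $Z_t=\ker(x-ts)[1]\oplus\operatorname{coker}(x-ts)$, and (5) applies to the kernel.

By (F3), $\operatorname{wide}(C)$ is the category of nilpotent $k[z]$-modules, which is generated by any nonzero object. So $G=X\oplus X'$ generates $\mathcal W$.

Use Beilinson's equivalence $D^b(\mathbb P^1)\simeq K^b(\operatorname{add}(\mathcal O\oplus\mathcal O(1)))$. Sending $\mathcal O$ to $X$, $\mathcal O(1)$ to $X'$, and the two coordinates to $s$ and $x$ defines an exact functor
$$\Phi:D^b(\mathbb P^1)\to D^b(\mathcal W),\qquad\Phi(\mathcal O_t)=Z_t.$$
The Kronecker algebra is hereditary, so every object in the image of $\Phi$ is obtained from sums of shifts of summands of $G$ by one cone. By (F4), $\Phi$ has a right adjoint $\Psi$.

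*The functor $\Psi\Phi$ preserves $D^{\le0}(\mathbb P^1)$.* For any integer $a$ and any point $p$, there is a map between $\mathcal O$ and $\mathcal O(a)$ whose cone is supported at $p$. Take $p=\infty$ if $t\in k$, and $p=0$ if $t=\infty$. Then (6) and (7) give
$$\operatorname{Hom}(\mathcal O_t,\Psi\Phi\mathcal O(a)[j])=\operatorname{Hom}(Z_t,\Phi\mathcal O(a)[j])\cong\operatorname{Hom}(Z_t,X[j])=0\qquad(j\ge2).$$
A nonzero coherent sheaf $H$ has $\operatorname{Ext}^1(\mathcal O_t,H)\ne0$ for $t$ in its support. Hence $\Psi\Phi\mathcal O(a)\in D^{\le0}$. The claim follows, because $D^{\le0}(\mathbb P^1)$ is the extension closure of the objects $\mathcal O(a)[j]$ with $j\ge0$.

Now let $M_0\in\mathcal W$. Use the counit to define triangles
$$\Phi\Psi M_j\to M_j\to M_{j+1}.$$
Since $\operatorname{RHom}(G,M_0)$ lies in degrees $\le1$, we have $\Psi M_0\in D^{\le1}$. The functor $\Psi$ sends the counit to a split epimorphism. So $\Psi M_{j+1}$ is a summand of $\Psi\Phi\Psi M_j[1]$, and by induction $\Psi M_j\in D^{\le1-j}$.

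Thus $\operatorname{RHom}(G,M_4)$ lies in degrees $\le-2$. Since $G$ generates and complexes split, $M_4$ itself has cohomology in degrees $\le-2$. By heredity, the map $M_0\to M_4$ is zero. So $M_0$ is a summand of an iterated extension of $\Phi\Psi M_0,\dots,\Phi\Psi M_3$. Every object of $D^b(\mathcal W)$ is a sum of shifts of objects of $\mathcal W$, so $G$ is a strong generator.

### Step 5. The contradiction.

By (F4), $D^b(\mathcal W)$ has a Serre functor $\nu$. Suppose $E\in\mathcal W$ is exceptional. Then $\nu^{-1}E=E'[p]$ for an exceptional $E'\in\mathcal W$. Here $p\in\{0,-1\}$, because $\operatorname{Hom}(\nu^{-1}E,E)\ne0$. Step 2 gives
$$\operatorname{Hom}(X,E)=0,\qquad\operatorname{Ext}(X,E)^*=\operatorname{Hom}(E'[p+1],X)=0.$$

So $\operatorname{RHom}(X,-)$ vanishes on all exceptional objects of $D^b(\mathcal W)$. The twist by $C$ is an autoequivalence sending $X$ to $X_1$. Hence $\operatorname{RHom}(X_1,-)$ vanishes on them too. But $X\oplus X_1$ generates $\mathcal W$. Therefore $\mathcal W$ has no exceptional objects.

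The category $\mathcal W$ is connected, so it is numerically finite by (F5). By Lemma 3.1 it is classical. By (R2) and (F4), it is $\operatorname{mod}kQ$ for a nonempty acyclic quiver. Its simple objects are then exceptional. This contradiction proves Theorem A. ∎

## 8. Consequences

### Proof of Corollary B

(a) A connected hereditary category is the directed union of its connected finitely generated wide subcategories. If these are all length categories, apply (F3). If one is not, then neither is any larger one, and all the larger ones are classical by Theorem A.

(b) The category is finitely generated, hence good. Its length factor is classical by (F4). ∎

### Proof of Theorem C

Choose a classical subcategory $\mathcal B\subset\mathcal A$ whose Euler form has maximal rank. By Lemma 3.1(b), $\mathcal B^\perp$ has no nonzero classical subcategory. By Theorem A, each finitely generated wide subcategory of $\mathcal B^\perp$ is therefore $\operatorname{nil}Q$ for a quiver with a loop at every vertex.

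For $X\in\operatorname{nil}Q$, restriction to one loop at each vertex gives a surjection
$$\operatorname{Ext}(X,X)\to\bigoplus_v\operatorname{Ext}_{k[z]}(X_v,X_v).$$
The target has dimension at least $\dim X$. Every finite chain of subobjects in $\mathcal B^\perp$ lies in one such subcategory. So each $X\in\mathcal B^\perp$ has length at most $\operatorname{ext}(X,X)$ in $\mathcal B^\perp$.

Thus $\mathcal B^\perp$ is a length category with no nonzero projectives. Consequently $N=0$ in (1), and $F$ is exact with kernel $\mathcal B$. Apply Lemma 3.3(b) to the length of $FX$, and then apply (F3). ∎

### Proof of Theorem D

Every object of $D^b(\operatorname{mod}k\Delta)=K^b(\operatorname{proj}k\Delta)$ lies in a full subcategory that is the derived category of a finite Dynkin quiver. So all indecomposables are bricks.

Conversely, suppose all indecomposables of $\mathcal A$ are bricks. Oriented cycles, non-Dynkin acyclic quivers and curves all give indecomposables that are not bricks. By Theorem A, every connected finitely generated wide subcategory $\mathcal B$ is derived equivalent to a Dynkin quiver.

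If their ranks are bounded, $\mathcal A$ is one of them. Otherwise there is one, $\mathcal B_0$, of rank at least $9$, such that all $\mathcal B\supset\mathcal B_0$ have type $A$, or all have type $D$.

We will find a set $\mathcal P$ of indecomposables with the following property. For every such $\mathcal B$, the set $\mathcal P\cap D^b(\mathcal B)$ consists of the summands of a tilting object whose endomorphism algebra is the incidence algebra of a finite poset $A_L$, respectively $D_L$.

This suffices. The nonzero Hom spaces then order $\mathcal P$ as a poset $\Delta=A_L$ or $D_L$. They are one-dimensional, and composites of nonzero maps are nonzero. Normalizing the maps to and from one fixed element of $L$ identifies $\mathcal P$ with $k\Delta$. The set $\mathcal P$ generates $D^b(\mathcal A)$ and has no morphisms in nonzero degrees. Keller's tilting theorem [K] then gives $D^b(\mathcal A)\simeq K^b(\operatorname{proj}k\Delta)$.

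To construct $\mathcal P$, recall that the indecomposables of $D^b(\mathcal B)$, up to even shifts, correspond bijectively to the roots in $K_0(\mathcal B)$. Let $\tau$ be the Auslander–Reiten translation of $D^b(\mathcal B)$.

*Type $A$.* The roots are the vectors $e_i-e_j$, and $\tau$ permutes the coordinates cyclically. The projectives of the linear quiver have classes $e_0-e_j$. Applying $\tau$ and $[1]$ shows that each *star* $\pm\{e_a-e_j:j\ne a\}$ is realized by a tilting object of the required form.

Fix distinct summands $P,P'$ of one such object in $D^b(\mathcal B_0)$. Let $\mathcal P$ consist of $P$, $P'$, and all indecomposables $Z$ with $(Z,P)=(Z,P')=1$ that have a nonzero morphism to or from $P$.

In any $\mathcal B\supset\mathcal B_0$, the roots $[P],[P']$ and the roots having product $1$ with both form a star. Shift the corresponding tilting object so that $P$ is a summand. The morphism condition then selects exactly its summands.

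*Type $D$.* Take projectives $P_2<\dots<P_{n-1}<P_\pm$, with classes $e_1-e_j$ and $e_1\pm e_0$. In these coordinates,
$$\chi(e_i,e_i)=\tfrac12,\qquad\chi(e_i,e_j)=\tfrac12=-\chi(e_j,e_i)\ \ (0<i<j),\qquad\chi(e_0,e_j)=0=\chi(e_j,e_0)\ \ (j>0).$$
The translation $\tau$ sends $e_0$ to $-e_0$ and permutes $\pm e_1,\dots,\pm e_{n-1}$ transitively. The roots $\gamma$ with $\chi(\gamma,P_\pm)=1$ and $\chi(P_\pm,\gamma)=0$, for both signs, are exactly the $e_1-e_j$ with $j\ge2$.

Fix the objects $P_\pm$ of $D^b(\mathcal B_0)$. Let $\mathcal P$ consist of these two objects and all indecomposables $Z$ such that, for both signs, $\operatorname{RHom}(Z,P_\pm)=k$ in degree zero and $\operatorname{RHom}(P_\pm,Z)=0$.

Let $\mathcal B\supset\mathcal B_0$. A root subsystem $D_m\subset D_n$ with $m\ge5$ is a coordinate subsystem. So the coordinate vectors for $\mathcal B_0$ are, up to sign, coordinate vectors for $\mathcal B$. The formulas for $\chi$ show that the two vectors $e_0$ agree up to sign. Hence some $\tau$-translate of the standard tilting object of $D^b(\mathcal B)$ has top summands with classes $[P_+]$ and $[P_-]$.

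Shift it so that $P_+$ is a summand. The members of $\mathcal P\cap D^b(\mathcal B)$ other than $P_\pm$ are then summands too, by their classes and the degree condition. At least one such member exists, coming from $\mathcal B_0$, and it forces $P_-$ to be a summand as well. So $\mathcal P\cap D^b(\mathcal B)$ is exactly the set of summands. ∎
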